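\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\RE}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Fm}{\mathcal{F}_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Approximate Nearest Neighbor Searching\\ below the $\eps^{-d/2}$ Storage Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\eps$-approximate nearest-neighbor queries among $n$ sites in $\RE^d$, for fixed $d$, with query time $O(\log(n/\eps))$. The best storage bounds known have been $O(n/\eps^{d/2})$ for the Euclidean metric and $O(n\log(1/\eps)/\eps^{d/2})$ for smooth scaling distances and admissible Bregman divergences. We lower the exponent in all three settings.

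Suppose that each site has its own scaling distance, whose unit ball is fat and has curvature bounded above and below. We achieve storage $n/\eps^{(d-1)/2}$ up to a polylogarithmic factor in $1/\eps$, and we prove that this exponent is optimal. If the curvature is only bounded above, we achieve the exponent $d/2-1/4$. For admissible Bregman divergences, and hence for the Euclidean metric, we achieve the exponent $d/2-\sqrt{d/2}+O(1)$.
\end{abstract}

\section{Introduction}

In nearest-neighbor searching, a set $S$ of $n$ \emph{sites} in $\RE^d$ is stored so that the site closest to a query point can be found quickly. In the \emph{$\eps$-approximate} version ($\eps$-ANN), any site whose distance is at most $1+\eps$ times the minimum may be reported. We take $d\ge2$ to be a constant, insist on query time $O(\log\frac n\eps)$, and ask how much storage is needed per site.

For the Euclidean metric, Har-Peled's approximate Voronoi diagram~\cite{Har01} uses roughly $1/\eps^d$ storage per site (see also~\cite{AMM09}). Arya, da Fonseca, and Mount~\cite{AFM17} reduced this to $O(1/\eps^{d/2})$ with a hierarchy of Macbeath regions. Abdelkader and Mount~\cite{AbM25} recently obtained the same bound with a simpler structure, and to our knowledge it has not been improved.

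Har-Peled and Kumar~\cite{HaK15} treated very general distance functions, with considerably more storage. For multiplicative weights, Gudmundsson, Seybold, and Wong~\cite{GSW} gave diagrams of size $O(n\log\frac1\eps/\eps^{d-1})$. The work closest to ours is that of Abdelkader, Arya, da Fonseca, and Mount~\cite{AAFM}. Using a technique called \emph{convexification}, they obtained storage $O(n\log\frac1\eps/\eps^{d/2})$ for two broad families of distances.

The exponent $d/2$ is natural, since it is the cost of approximating a convex function of $d$ variables. However, a convex function that is this hard to approximate is the envelope of many sites, and the earlier bounds pay for one such function at every site. We show that this can be avoided for both families of~\cite{AAFM}. Here is the first.

\begin{description}
\item[Scaling Distance Functions:] Site $p_i$ comes with a convex body $K_i$ that has the origin in its interior, and $f_i(q)=\min\{\lambda\ge0: q-p_i\in\lambda K_i\}$.
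\end{description}

A body is \emph{fat} if it is nested between two balls about the origin of comparable radii. It is \emph{smooth} if its radii of curvature are at least a constant times its diameter, and \emph{round} if they are at most a constant times its diameter. (See Section~\ref{s:notation}.) The hypothesis stated in the introduction of~\cite{AAFM} is fat, smooth, and round, while the formal definition given there omits roundness. Multiplicatively weighted Euclidean distances, and site-dependent Mahalanobis distances of bounded condition number, have all three properties. The weighted $\ell_k$ distances with $k>2$ are fat and smooth, but not round.%
\footnote{The range $1<k<2$ is also listed in~\cite{AAFM}. These unit balls have unbounded curvature, so they are not smooth in the present sense, and we make no claim about them.}

\begin{theorem}[ANN for Scaling Distances]\label{t:scaling}
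Let $0<\eps\le1/2$, and let each of $n$ sites in $\RE^d$ have its own fat, smooth convex body. If the bodies are also round, then $\eps$-ANN queries can be answered with
\[
 \text{Query time: } O\Big(\log\frac n\eps\Big)
 \quad\text{and}\quad
 \text{Space: } O\bigg(\frac{n\log^6\frac1\eps}{\eps^{(d-1)/2}}\bigg).
\]
Without roundness, the same query time is achieved with space $O(n\log^5\frac1\eps/\eps^{d/2-1/4})$.
\end{theorem}

A query evaluates only $O(1)$ distance functions. The exponent $(d-1)/2$ cannot be lowered, even if such evaluations are free and the query time is unlimited.

\begin{theorem}[Lower Bound]\label{t:lower}
Let $t\ge0$ be an integer, let $n\ge2(t+1)$, and let $\eps$ be sufficiently small. Consider a deterministic data structure that answers $\eps$-ANN queries for any $n$ sites with fat, smooth, round bodies (for suitable fixed constants). Suppose that a query has access to the bodies only through the stored bits and at most $t$ evaluations of distance functions. Then the worst-case number of stored bits is
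\[
 \Omega\bigg(\frac{n}{(t+1)^2\,\eps^{(d-1)/2}}\bigg).
\]
\end{theorem}

For the second family we can go much further.

\begin{description}
\item[Bregman Divergence:] For a strictly convex, twice differentiable function $F$ on an open convex set $\XX$, the divergence of a query $q\in\XX$ from a site $p\in\XX$ is
\[
 D(q,p)=F(q)-F(p)-\ang{\nabla F(p),q-p}.
\]
Following~\cite{AAFM}, it is \emph{$\tau$-admissible} if for all $q,p\in\XX$,
\[
 |\nabla_qD(q,p)|\,|q-p|\le\tau D(q,p)
 \quad\text{and}\quad
 \|\nabla^2F(q)\|\,|q-p|^2\le\tau^2D(q,p).
\]
\end{description}

\begin{theorem}[ANN for Bregman Divergences]\label{t:bregman}
Let $m$ be the largest integer with $m(m-1)\le2d$, and let
\[
 e(d)=\frac{d^2}{2(d+m)}=\frac d2-\sqrt{\frac d2}+O(1).
\]
For $0<\eps\le1/2$, constant $\tau$, and any $\tau$-admissible Bregman divergence, $\eps$-ANN queries among $n$ sites can be answered with
\[
 \text{Query time: } O\Big(\log\frac n\eps\Big)
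 \quad\text{and}\quad
 \text{Space: } O\bigg(\frac{n\log\frac1\eps}{\eps^{e(d)}}\bigg).
\]
The same holds for the Euclidean metric, whose square is a $2$-admissible divergence.
\end{theorem}

For example, $e(3)=3/4$, $e(4)=8/7$, and $e(10)=10/3$, where the previous exponents were $3/2$, $2$, and $5$. For every $d\ge3$ we have $e(d)<(d-1)/2$, so Euclidean searching has a strictly smaller exponent than searching with site-dependent bodies.

Our results leave three things open. For bodies that are smooth but not round, the optimal exponent lies between $(d-1)/2$ and $d/2-1/4$, and we do not determine it. We do not claim that $e(d)$ is optimal. Finally, as in~\cite{AAFM}, we bound storage and query time but not construction time.

\subsection{Methods}

Convexification adds one quadratic function to all the distance functions, so that their lower envelope becomes concave. The curvature of this quadratic must then be approximated everywhere, at a cost of $1/\eps^{d/2}$. This happens even with a single site, although a scaling distance is linear along every ray from its site.

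We therefore remove convexification from the data structure and use it only in the analysis. We attach to each point a convex \emph{cell}, on which all the competitive functions are nearly affine and nearly equal. For the Euclidean metric, these cells are essentially the distance-based Macbeath regions of~\cite{AbM25}. They are searched through a hierarchy of ellipsoids, as in~\cite{AFM17,AbM18}.

The main work is to count the cells. We smooth the convexified envelope with a logarithmic Laplace transform, a device used in convex geometry by Klartag~\cite{Kla06}, and integrate the determinant of its Hessian. The outcome is in the spirit of the correspondence between primal and polar Macbeath regions in~\cite{RAFM}. It saves a factor of $\sqrt\eps$ wherever the functions that shape a cell differ substantially. For round bodies, we show that every cell lies in a tube in which this happens after rescaling, and that few tubes are charged to each site. For Bregman divergences, the envelope bounds a polytope with few facets, and we follow each point down a flag of its faces. (Flags were related to Hilbert volume, in a different regime, by Vernicos and Walsh~\cite{VeW}.)

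\medskip

Section~\ref{s:prelim} gives preliminaries, and Section~\ref{s:cells} develops the cells. Sections~\ref{s:scaling}, \ref{s:bregman}, and~\ref{s:lower} prove Theorems~\ref{t:scaling}, \ref{t:bregman}, and~\ref{t:lower}, respectively. Four technical proofs are deferred to Section~\ref{s:deferred}.

\section{Preliminaries}\label{s:prelim}

\subsection{Definitions and Notation}\label{s:notation}

We write $|\cdot|$ for the Euclidean norm, $\BB$ for the unit ball, and $L=\log\frac1\eps$. The notation $a\lesssim b$ means $a=O(b)$, and $a\approx b$ means $a=\Theta(b)$. Constants may depend on $d$, $\tau$, and the parameters $\gamma,\sigma$ below. We may assume that $\eps$ is smaller than a suitable constant, and it suffices to achieve the factor $1+O(\eps)$. A number is \emph{dyadic} if it is an integer power of two. Upper bounds on storage count words, each holding a real number or an index.

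Fix $\gamma,\sigma\in(0,1]$. A body $K$ is \emph{fat} if $\gamma R\,\BB\subseteq K\subseteq R\,\BB$ for some $R$. It is \emph{smooth} if each boundary point lies on a ball of diameter $\sigma\diam K$ contained in $K$. It is \emph{round} if each boundary point lies on the boundary of a ball of diameter $\diam K/\sigma$ containing $K$. Like~\cite{AAFM}, we work with Hessians, and we assume that boundaries are of class $C^2$. Let $w_i=1/\diam K_i$. Except for its last claim, the next lemma is a variant of the admissibility bounds of~\cite{AAFM}.

\begin{lemma}\label{l:deriv}
Let $K_i$ be fat and smooth, let $x\ne p_i$, and let $v^\perp$ be the component of a vector $v$ orthogonal to $x-p_i$. Then $f_i(x)\approx w_i|x-p_i|$, $|\nabla f_i(x)|\approx w_i$, $\ang{\nabla f_i(x),x-p_i}=f_i(x)$, and
\[
 0\le\nabla^2f_i(x)[v,v]\lesssim\frac{w_i|v^\perp|^2}{|x-p_i|}.
\]
If $K_i$ is round, the last inequality also holds in reverse.
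\end{lemma}

\subsection{Subdividing Space}\label{s:boxes}

We use a simple variant of the approximate Voronoi diagram~\cite{Har01,AMM09}. For a cube $Q$, let $s(Q)$ be its side length, and let $N(Q)$ be the concentric cube of side $20d\,s(Q)$. If $Q$ is a (half-open) dyadic cube, $\widehat Q$ denotes its parent. Note that $N(Q)\subseteq N(\widehat Q)$.

\begin{lemma}\label{l:packing}
For a finite set $P$ and $0<\lambda\le1/2$, there are $O(|P|\log\frac1\lambda)$ dyadic cubes $Q$ with $\diam(P\cap N(Q))\ge\lambda s(Q)$.
\end{lemma}

\begin{proof}
By~\cite{CaK95}, there are $O(|P|)$ pairs of subsets $(A,A')$, each with $\diam A,\diam A'\le\dist(A,A')$, such that any two points of $P$ are split by some pair. Charge $Q$ to the pair splitting two farthest points of $P\cap N(Q)$. A pair at distance $\ell$ is charged only by cubes with $\ell\lesssim s(Q)\lesssim\ell/\lambda$, and by $O(1)$ cubes of each size.
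\end{proof}

Let $\QQ$ be the set of dyadic cubes with $\diam(S\cap N(Q))\ge\eps s(Q)$. A \emph{box} is a dyadic cube $B\notin\QQ$ with $\widehat B\in\QQ$. There are $O(nL)$ boxes, which may be nested. A compressed quadtree of size $O(nL)$ finds the smallest cube of $\QQ$ containing a query $q$ in time $O(\log(nL))$~\cite[Ch.~2]{Har11}. Its child containing $q$ is a box $B$. We call $I=S\cap N(B)$ the \emph{inner cluster}, and we call the remaining sites \emph{outer}. If no cube of $\QQ$ contains $q$, we set $I=S$.

\begin{lemma}\label{l:inner}
Every $p\in I$ satisfies $|q-p|\ge\diam(I)/(2\eps)$.
\end{lemma}

\begin{proof}
Let $\rho=\diam I>0$, and let $Q$ be the dyadic cube containing $q$ with side in $(\rho/2\eps,\rho/\eps]$. If the claim fails, then $I\subseteq N(Q)$, and so $Q\in\QQ$. In this case $B$ exists, and $s(Q)\le\rho/\eps<s(B)$ since $B\notin\QQ$. This contradicts the minimality of $\widehat B$.
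\end{proof}

\section{Cells and Convexification}\label{s:cells}

\subsection{A Hierarchy of Cells}

Fix a cube $\Omega$ and a radius $r>0$, and let $\Omega^+=\Omega+r\BB$. Let $f_1,\dots,f_k$ be convex functions on $\RE^d$ that are differentiable on $\Omega^+$, with lower envelope $\Fm$. The \emph{owner} $j=j(x)$ of $x\in\Omega^+$ is the least index attaining $\Fm(x)$. Given a \emph{level} $h>0$, define
\[
 g_i=f_i(x)-\Fm(x)+h,\qquad
 \xi_i=\nabla f_i(x)-\nabla f_j(x),
\]
\[
 \Delta_i(v)=f_i(x+v)-f_i(x)-\ang{\nabla f_j(x),v}.
\]
We call $g_i\ge h$ the \emph{gap} of $i$. Let $E_0=r\BB$, and for $i\ge1$ let $E_i=\{v:\Delta_i(v)\le g_i\text{ and }\Delta_i(-v)\le g_i\}$. Each $\Delta_i$ is convex, so these sets are convex and centrally symmetric. The \emph{cell} of $x$ is
\[
 E=E(x,h)=\bigcap_{i\ge0}E_i .
\]
Let $\|\cdot\|_i$ be the seminorm with unit ball $E_i$, so that $\|\cdot\|=\max_i\|\cdot\|_i$ has unit ball $E$. An index $i\ge0$ is \emph{tight} at $x$ if $\|v\|_i=\|v\|$ for some $v\ne0$. Let $J(x)$ consist of the owner and the tight indices $i\ge1$. We will use two immediate facts.
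\begin{itemize}
\item If $0$ is not tight, then $E=\bigcap_{i\in J(x)}E_i$.
\item If some $v$ with $|v|=r$ lies in $E_i$ for all $i\in J(x)$, then $0$ is tight.
\end{itemize}

\begin{lemma}[Stability]\label{l:stable}
$E(x,h/2)\subseteq E(x,h)\subseteq2E(x,h/2)$. Moreover, if $x,y\in\Omega^+$ and $y\in x+\frac14E(x,h)$, then $E(y,h)\supseteq\frac1{12}E(x,h)$ and $f_{j(x)}(y)\le\Fm(y)+h/2$.
\end{lemma}

Applying the lemma twice shows that if $y\in x+\frac1{48}E(x,h)$, then the norms at $x$ and $y$ agree within a factor of $12$. The number of cells needed to cover a set $U\subseteq\Omega^+$ is measured by
\[
 V_h(U)=\int_U\frac{dx}{\vol E(x,h)}.
\]
This quantity is invariant under affine changes of coordinates.

\begin{lemma}[Searching]\label{l:search}
Suppose that $\diam\Omega\lesssim r$, and that $E(x,H)$ contains a ball of radius $\approx r$ about the origin for all $x\in\Omega$. There is a data structure that, given $q\in\Omega$, finds $i$ with $f_i(q)\le\Fm(q)+\eps H$ in time $O(L)$. Its storage is $O(\sum_\alpha V_{\alpha H}(\Omega^+))$, summed over dyadic $\alpha\in[\eps,1]$.
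\end{lemma}

\begin{proof}
Let $\lambda=1/(48\cdot145\sqrt d)$. At each level $h=\alpha H$, choose a maximal set of \emph{centers} $x\in\Omega$ whose bodies $x+\lambda E(x,h)$ are disjoint. By stability, each body contributes at least a constant to $V_h(\Omega^+)$, which bounds the number of centers.

For any $q\in\Omega$, the body $q+\lambda E(q,h)$ meets that of some center $x$. Comparing norms through a common point gives $q\in x+145\lambda E(x,h)$. By John's theorem, we can store at each center an ellipsoid nested between $x+145\lambda E$ and $x+\frac1{48}E$. The ellipsoids of each level cover $\Omega$.

Link each ellipsoid to those of the next finer level that it meets. Linked centers have comparable norms, so by packing each ellipsoid has $O(1)$ links. Similarly, the top level has $O(1)$ centers. A query descends through ellipsoids containing $q$ and reports the owner of the last center. That level is below $2\eps H$, so the answer is correct by Lemma~\ref{l:stable}.
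\end{proof}

In our applications, the axes of an ellipsoid are between $\Omega(\eps r)$ and $r$, and it is needed only up to a constant factor. So $O(L)$ bits describe it relative to $\Omega$, and the word counts do not conceal numbers of high precision.

\subsection{Counting Cells}

Convexification enters through the following lemma.

\begin{lemma}\label{l:laplace}
Let $f_1,\dots,f_k$ be $C^2$ functions on $\BB$, not necessarily convex, with gradients and Hessians of norm $O(1)$. For every $\eta>0$ there is a smooth convex function $\Phi_\eta$ with $|\nabla\Phi_\eta|\lesssim1$ such that for all $x\in\BB$, all $i$, and all $v$,
\[
 \nabla^2\Phi_\eta(x)[v,v]\gtrsim\frac{\eta\,\ang{\xi_i,v}^2}{(f_i(x)-\Fm(x)+\eta)^2}.
\]
\end{lemma}

We apply it after a change of coordinates. Consider an ellipsoid $\Pi\supseteq U$, a height $H\ge h$, and a set of indices $\GG$ that contains $J(x)$ for all $x\in U$. \emph{Normalize} by mapping $\Pi$ affinely to $\BB$ and dividing all function values, as well as $h$, by $H$. We call $(\Pi,H,\GG)$ a \emph{frame} for $U$ if the following hold after normalization.
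\begin{enumerate}
\item[(F1)] On $2\BB$, the functions of $\GG$ are $C^2$ with Hessians of norm $O(1)$, and any two of them differ by $O(1)$ in value and in gradient.
\item[(F2)] If $0$ is tight at some point of $U$, then $\|v\|_0\lesssim|v|$ for all $v$.
\end{enumerate}

\begin{lemma}[Counting]\label{l:count}
Suppose that $U$ has a frame, and that all quantities are normalized. Set $g_0=1$.
\begin{enumerate}
\item[(a)] $\int_U(\vol E)^{-2}\,dx\lesssim h^{-d}$, and hence $V_h(U)\lesssim h^{-d/2}$.
\item[(b)] If $0$ is tight throughout $U$, then $V_h(U)\lesssim h^{-(d-1)/2}$.
\item[(c)] If at each $x\in U$ some $i\in J(x)$ has $g_i+|\xi_i|\gtrsim1$, then $V_h(U)\lesssim h^{-(d-1)/2}\log\frac2h$.
\item[(d)] For each $x\in U$ let $v=v(x)$ be a unit vector, and let $i=i(x)$ satisfy $\|v\|_i=\|v\|$. Then
\[
 V_h(U)\lesssim h^{-(d-1)/2}\Big(\log\frac2h\int_U\frac{\|v\|}{\sqrt{g_i}}\,dx\Big)^{1/2}.
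\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\GG$ we have $g_i\lesssim1$, and $\Delta_i(v)\le|\ang{\xi_i,v}|+O(|v|^2)$ when $|v|\le1$. Therefore
\begin{equation}\label{e:norm}
 \|v\|_i\lesssim\frac{|\ang{\xi_i,v}|}{g_i}+\frac{|v|}{\sqrt{g_i}}.
\end{equation}
Setting $\xi_0=0$, this also holds for $i=0$ if it is tight.

Apply Lemma~\ref{l:laplace} to $\GG$, after subtracting one of its members from all of them. For dyadic $\eta$ with $h\lesssim\eta\lesssim1$, let $A=A_\eta(x)$ be the Hessian of $|x|^2+\Phi_h+\Phi_\eta$, and write $A(v)=v^\intercal Av$. The gradient of this function is injective and bounded on $\BB$. So the change-of-variables formula gives
\begin{equation}\label{e:budget}
 \int_\BB\det A_\eta\,dx\lesssim1 .
\end{equation}
All eigenvalues of $A$ are at least $2$. Combining \eqref{e:norm} with the bound for $\Phi_h$ gives $h\|v\|^2\lesssim A(v)$ for all $v$. Thus $E$ contains a copy of the ellipsoid $\{A\le1\}$ scaled by a factor $\approx\sqrt h$. This gives $(\vol E)^{-2}\lesssim h^{-d}\det A$, and (a) follows.

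For any $v\ne0$, the cell also contains $\pm v/\|v\|$. Taking the convex hull with the scaled ellipsoid, we obtain
\begin{equation}\label{e:hull}
 \frac1{\vol E}\lesssim h^{-(d-1)/2}\,\sqrt{\det A}\,\frac{\|v\|}{\sqrt{A(v)}}.
\end{equation}
Now suppose that $\|v\|=\|v\|_i$ and $g_i\approx\eta$. The bound for $\Phi_\eta$ gives $\ang{\xi_i,z}^2/\eta\lesssim A(z)$ for all $z$. Together with \eqref{e:norm}, this yields
\begin{equation}\label{e:gain}
 \eta\|v\|^2\lesssim A(v)\qquad\text{and}\qquad\det A\gtrsim1+|\xi_i|^2/\eta .
\end{equation}
If $g_i+|\xi_i|\gtrsim1$, then $\det A\gtrsim1/\eta$. So \eqref{e:hull} is $O(h^{-(d-1)/2}\det A)$, and we may integrate using \eqref{e:budget}. Taking $i=0$ and $\eta=1$ proves (b). Summing over the $O(\log\frac2h)$ values of $\eta$ proves (c) when $i$ is tight. If $i$ is instead the owner, then $h\gtrsim1$ and (a) suffices.

For (d), we have $\|v\|^2/A(v)\lesssim\min(\|v\|^2,1/\eta)\le\|v\|/\sqrt\eta$. Apply the Cauchy--Schwarz inequality to \eqref{e:hull} on the part of $U$ where $g_i\approx\eta$, and once more to the sum over $\eta$.
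\end{proof}

\subsection{A Short Example}

To illustrate part (b), we recover a known bound on Macbeath regions~\cite{AFM17,AbM18}, in the form needed in Section~\ref{s:bregman}. Let $P$ be a convex polytope with centroid $c$. For $z\in P$, let $M_P(z)=(P-z)\cap(z-P)$. Writing $z=c+(1-t)(z'-c)$ with $z'\in\partial P$, we call $t$ the \emph{depth} of $z$.

\begin{lemma}\label{l:macbeath}
If $P$ has constant dimension $\nu\ge1$ and $0<\beta\le1$, then the integral of $1/\vol M_P(z)$ over the points of depth in $(\beta/2,\beta]$ is $O(\beta^{-(\nu-1)/2})$.
\end{lemma}

\begin{proof}
By affine invariance, assume that $c=0$ and $\BB\subseteq P\subseteq O(1)\BB$. Then $M_P(z)\supseteq t\BB$, so we may assume that $\beta\le1/2$. Write $P=\{z:\ell_i(z)\le1\text{ for all }i\}$ with $\ell_i$ linear, and form cells for $f_i=-\ell_i$ with $h=\beta$ and $r=1/4$. (Nothing above required the dimension to exceed one.)

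Let $U=2P\setminus\frac12P$. It has a frame with $H=1$ and $\Pi$ a ball of constant radius. At $x\in U$, the radial vector $v$ of length $r$ satisfies $|\ang{\xi_i,v}|\le\ell_j(x)-\ell_i(x)\le g_i$. So $0$ is tight, and $V_\beta(U)\lesssim\beta^{-(\nu-1)/2}$.

At a point $z$ of the given depth, $1-\ell_i(z)\ge g_i/2$. Hence $M_P(z)$ contains $\frac12(E\cap\ker\ell_j)$ as well as $t\BB$, and so $\vol M_P(z)\gtrsim\beta\vol E(z,\beta)$. Scaling $z$ by a factor in $[1,2]$ changes its cell by at most a constant factor. The points in question form a shell of radial thickness $O(\beta)$, so the integral is $O(V_\beta(U))$.
\end{proof}

\section{Answering ANN Queries for Scaling Distance Functions}\label{s:scaling}

\subsection{Sites Separated from a Cube}\label{s:separated}

Let $Q$ be a cube of side $s$, and consider sites lying outside $N(Q)$. Here we allow sites to coincide. Let $H$ be the value of their lower envelope at the center of $Q$. We form cells with $\Omega=Q$, $h=\eps H$, and $r=c_0s$, for a small constant $c_0$. Let $\Pi_Q\supseteq Q^+$ be the ball of radius $ds$ concentric with $Q$, and let $2\Pi_Q$ be its concentric double.

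By Lemma~\ref{l:deriv}, on $2\Pi_Q$ each $f_i$ varies by at most a constant factor, $|\nabla f_i|\lesssim f_i/s$, and $\|\nabla^2f_i\|\lesssim f_i/s^2$. Thus $\Delta_i(v)\lesssim f_i(x)|v|/s$ for $|v|\le2r$. This has two consequences. First, Lemma~\ref{l:search} applies, and its additive error $\eps H$ is a relative error of $O(\eps)$. Second, if $c_0$ is small enough, a site with $f_i(x)>2\Fm(x)$ has $E_i\supseteq2r\BB$ and is not tight. So $\Pi_Q$, $H$, and the sites with $f_i\le2\Fm$ somewhere in $Q^+$ form a frame for $Q^+$. We call it the \emph{standard frame}.

\begin{lemma}\label{l:tight}
For suitable constants $c_0,c_1>0$, index $0$ is tight at $x$ in each of the following cases.
\begin{enumerate}
\item[(i)] All the sites of $J(x)$ are at distance at least $s/\eps$ from $x$.
\item[(ii)] The sites of $J(x)$ form a set of diameter at most $c_1\eps|x-p_j|$.
\end{enumerate}
\end{lemma}

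\begin{proof}
In case (i), the gradients of these functions have norm $O(\eps H/s)$. So for $|v|=r$ we have $\Delta_i(v)=O(c_0\eps H)$, which is at most $h$.

In case (ii), let $v=\lambda(x-p_j)$ have length $r$, so that $\lambda\le1/2$. Moving $p_i$ to $p_j$ changes $f_i$ by $O(c_1\eps H)$ and makes it linear along the ray from $p_j$ through $x$. Since $\ang{\nabla f_j(x),v}=\lambda f_j(x)$, we get
\[
 \Delta_i(\pm v)\le\lambda\big(f_i(x)-f_j(x)\big)+O(c_1\eps H)\le g_i . \qedhere
\]
\end{proof}

\subsection{Sites at a Single Scale}

The \emph{shell} of a dyadic cube $Q$ is the set of sites $S_Q=S\cap(N(\widehat Q)\setminus N(Q))$. The next lemma is the heart of Theorem~\ref{t:scaling}.

\begin{lemma}\label{l:single}
For any $k\ge1$ sites of $S_Q$, we have $V_{\eps H}(Q^+)\lesssim\eps^{-d/2}$ and
\[
 V_{\eps H}(Q^+)\lesssim
 \begin{cases}
 kL^3\,\eps^{-(d-1)/2}&\text{if the bodies are fat, smooth, and round,}\\
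 kL^{3/2}\,\eps^{-d/2+1/4}&\text{if the bodies are fat and smooth.}
 \end{cases}
\]
\end{lemma}

The first bound is Lemma~\ref{l:count}(a). For the other two, scale so that $s=H=1$. Only the sites of the standard frame matter. Each has $w_i\approx1$ and lies at distance $\approx1$ from every point of $2\Pi_Q$.

\begin{proof}[Proof for round bodies]
By Lemma~\ref{l:count}(b), we need only consider points where $0$ is not tight.

\medskip\noindent\emph{Step 1: Classifying the points.}
Given such a point $x$, choose $a,b\in J(x)$ with $p_a$ and $p_b$ farthest apart, and let $\rho$ be dyadic with $\rho/2<|p_a-p_b|\le\rho$. By Lemma~\ref{l:tight}(ii), $\eps\lesssim\rho\lesssim1$. Let $o$ be a point of the grid $c_2\rho\,\mathbb Z^d$ nearest to $p_b$, for a small constant $c_2$. Let $u=(x-o)/|x-o|$. For $\theta>0$ write $\ell=\min(1,\theta/\rho)$. Let $\theta$ be the least dyadic number such that
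\begin{equation}\label{e:theta}
 g_i\le\theta^2,\qquad|\xi_i|\le\theta,\qquad|\ang{\xi_i,u}|\le\theta^2/\ell=\theta\max(\theta,\rho)
 \qquad\text{for all }i\in J(x).
\end{equation}
Then $\sqrt\eps\le\theta\lesssim1$ and $\ell\gtrsim\theta$. One of these conditions fails for $\theta/2$, so
\begin{equation}\label{e:extreme}
 g_i+\theta|\xi_i|+\ell\,|\ang{\xi_i,u}|\gtrsim\theta^2\qquad\text{for some }i\in J(x).
\end{equation}
Classify the points by $(a,\rho,o,\theta)$. Given $a$ and $\rho$ there are $O(1)$ choices for $o$, so there are $O(kL^2)$ classes. It is important that $b$ is not part of the classification.

Fix a class, and partition the rays from $o$ into $O(\theta^{-(d-1)})$ cones of angular diameter at most $\theta$. Let $U$ be the part of the class in one cone. It suffices to show that $V_\eps(U)\lesssim(\theta^2/\eps)^{(d-1)/2}L$.

\medskip\noindent\emph{Step 2: $U$ lies in a short tube.}
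We claim that for any $x,x'\in U$, the number $t=|x'-o|-|x-o|$ satisfies $|t|\lesssim\ell$. This is trivial if $\theta\ge c_3\rho$, where $c_3$ is a small constant. So assume that $\theta<c_3\rho$, and hence $\ell=\theta/\rho$. Let $b$ and $u$ be as chosen for $x$, and let $\phi=f_a-f_b$. By \eqref{e:theta},
\begin{equation}\label{e:jet}
 |\phi(x)|\le\theta^2,\qquad|\nabla\phi(x)|\le2\theta,\qquad|\ang{\nabla\phi(x),u}|\le2\theta\rho .
\end{equation}
Since $a\in J(x')$, we also have
\begin{equation}\label{e:visible}
 \phi(x')\le f_a(x')-\Fm(x')\le\theta^2 .
\end{equation}

We first show that $p_a$ is far from the line through $o$ and $x$. Let $e=p_b-p_a$. The identity $\ang{\nabla f_i(x),x-p_i}=f_i(x)$ gives
\[
 \ang{\nabla f_a(x),e}=\phi(x)-\ang{\nabla\phi(x),x-p_b}.
\]
Since $x-p_b=|x-o|u+O(\rho)$, by \eqref{e:jet} this is $O(\theta\rho)=O(c_3\rho)$. Next, $\ang{\nabla f_a(x),u}\gtrsim1$. Indeed, $\nabla f_a(x)$ is within $2\theta$ of $\nabla f_b(x)$, and $u$ is within $O(c_2)$ of the direction of $x-p_b$. Writing $e=\lambda u+e'$ with $e'\perp u$, we conclude that $|\lambda|\lesssim|e'|+c_3\rho$. As $|e|>\rho/2$, it follows for small $c_3$ that $|e'|\gtrsim\rho$. The site $p_b$ is within $O(c_2\rho)$ of the line. So for small $c_2$, the distance from $p_a$ to the line is $\approx\rho$.

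Let $x''=x+tu$. It is within $O(\theta)$ of $x'$, so the segment $xx''$ lies in $2\Pi_Q$. On this segment, Lemma~\ref{l:deriv} gives $\nabla^2f_a[u,u]\approx\rho^2$ and $\nabla^2f_b[u,u]\lesssim c_2^2\rho^2$. (This is our only use of roundness.) Hence $\nabla^2\phi[u,u]\gtrsim\rho^2$. Both Hessians are positive semidefinite and bounded, so also $|(\nabla^2\phi)u|\lesssim\rho$. Integrating from $x$, for some constant $c>0$,
\[
 \phi(x'')\ge c\rho^2t^2-2\theta\rho|t|-\theta^2
 \qquad\text{and}\qquad
 |\nabla\phi(x'')|\lesssim\theta+\rho|t| .
\]
Moving the remaining distance $O(\theta)$ to $x'$ gives $\phi(x')\ge c\rho^2t^2-O(\theta\rho|t|+\theta^2)$. By \eqref{e:visible}, $\rho|t|\lesssim\theta$, as claimed.

\medskip\noindent\emph{Step 3: Counting within the tube.}
Let $u_0$ be a direction in the cone. By Step~2, $U$ is covered by $O(1)$ ellipsoids centered in $U$, with semi-axis $\approx\ell$ along $u_0$ and semi-axes $\approx\theta$ orthogonal to it. We take them small enough that their doubles lie in $2\Pi_Q$. Let $\Pi$ be one of them, and let $\GG$ be the union of $J(x)$ over $x\in U\cap\Pi$. We check that $(\Pi,\theta^2,\GG)$ is a frame for $U\cap\Pi$. Condition (F2) is vacuous.

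Every site of $\GG$ is within $O(\rho)$ of $o$. So for $y\in2\Pi$ and $i\in\GG$, the component of $u_0$ orthogonal to $y-p_i$ is $O(\theta+\rho)$. If $v$ is a radius of $\Pi$, then its component orthogonal to $y-p_i$ is $O(\theta+\ell(\theta+\rho))=O(\theta)$. By Lemma~\ref{l:deriv}, $\nabla^2f_i(y)[v,v]\lesssim\theta^2$. Thus the normalized Hessians are bounded.

Since $|u-u_0|\le\theta$ and $\theta\lesssim\ell\le1$, the normalized length of a gradient $\xi$ at $x\in U$ is
\[
 \approx\big(\theta|\xi|+\ell\,|\ang{\xi,u}|\big)/\theta^2 .
\]
By \eqref{e:theta}, each function of $\GG$ is therefore within $O(1)$ of $f_a$, in normalized value and gradient, at some point of $\Pi$. The Hessian bound extends this to $2\Pi$, which proves (F1). Finally, \eqref{e:extreme} is the hypothesis of Lemma~\ref{l:count}(c). The normalized level is $\eps/\theta^2$, so $V_\eps(U\cap\Pi)\lesssim(\theta^2/\eps)^{(d-1)/2}L$.
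\end{proof}

\begin{proof}[Proof without roundness]
Apply Lemma~\ref{l:count}(d) in the standard frame, taking $v(x)$ in the direction of $x-p_j$. Points with $i(x)=0$ contribute $O(1)$ to the integral. Elsewhere $g_i\ge\eps$. So it suffices to show, for each of the $k^2$ pairs $(j,i)$, that the integral of $\|v\|_i$ over the points with $j(x)=j$ and $i(x)=i$ is $O(L^2)$. The lemma then gives
\[
 V_\eps(Q^+)\lesssim\eps^{-(d-1)/2}\big(L\cdot k^2L^2\eps^{-1/2}\big)^{1/2}=kL^{3/2}\eps^{-d/2+1/4}.
\]

Use polar coordinates about $p_j$, and parametrize a ray by the distance $t$ from $p_j$. Along it $f_j$ is linear, so $\phi=f_i-f_j+\eps$ is convex. At the points in question, $t\approx1$, $g_i=\phi(t)$, and $\Delta_i(\pm\lambda v)=\phi(t\pm\lambda)-\phi(t)$ for $0\le\lambda\le t$. Group these points by the dyadic number $y$ with $y\le\phi(t)<2y$. There are $O(L)$ groups, and each lies in an interval $\{t>0:\phi(t)<2y\}$. If $t$ is at distance $\lambda$ from the nearest endpoint of this interval, then $\|v\|_i\le1/\lambda$. Also $\|v\|_i\lesssim1/\eps$ by \eqref{e:norm}. So each group contributes $O(L)$ along the ray.
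\end{proof}

\subsection{ANN Data Structure for Scaling Functions}

Locate the query $q$ as in Section~\ref{s:boxes}. We obtain one candidate from the inner cluster and $O(1)$ candidates from the outer sites, and we report the closest of them.

\paragraph{The inner cluster.}
Following~\cite{AAFM}, move all the sites of $I$ to one of them, $p$, keeping their bodies. By Lemmas~\ref{l:deriv} and~\ref{l:inner}, this changes each distance to $q$ by a factor of $1\pm O(\eps)$. The nearest site now depends only on the direction of $q-p$. Cover the unit sphere about $p$ by $O(1)$ cubes $Q$ with $p\notin N(Q)$, and apply Lemma~\ref{l:search} in each. By Lemma~\ref{l:tight}(ii), $0$ is tight at every point and every level. So the storage is $O(\eps^{-(d-1)/2})$ per box, by Lemma~\ref{l:count}(b).

\paragraph{The outer sites.}
The outer sites of a box $B$ are partitioned by the shells $S_Q$, for dyadic cubes $Q\supseteq B$. A dense cluster may occur in shells of very many sizes, so we set such clusters aside. Among the balls of radius $c_1\eps s(Q)/2$ centered at sites of $S_Q$, take one containing the most sites of $S_Q$. These sites form the \emph{core} $C_Q$. Let $R_Q=S_Q\setminus C_Q$ and $k_Q=|R_Q|$.

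\begin{lemma}\label{l:shells}
Summing over all dyadic cubes, $\sum_Q\min(k_Q,\eps^{-1/2})\lesssim nL^2$.
\end{lemma}

\begin{proof}
Fix an integer $t\ge1$, and draw two independent samples of $S$, each at rate $1/t$. Suppose that $k_Q\ge t$. Then every site of $S_Q$ has at least $t$ sites of $S_Q$ farther than $c_1\eps s(Q)/2$ from it. With probability at least $(1-1/e)^2$, the first sample contains a site of $S_Q$ and the second contains a site of $S_Q$ that far from it. Apply Lemma~\ref{l:packing} to the union of the samples and the cubes $\widehat Q$, and take expectations. This shows that $O(nL/t)$ cubes have $k_Q\ge t$. Multiply by $2t$ and sum over dyadic $t\in[1,\eps^{-1/2}]$.
\end{proof}

Let $m_0$ be a large integer constant. For each residue modulo $m_0$, consider the cubes $Q\supseteq B$ for which $\log_2s(Q)$ has this residue. Form one group of sites from their cores and another from their sets $R_Q$. Apply Lemma~\ref{l:search} on $B$ to each nonempty group, as in Section~\ref{s:separated}. The total query time is $O(\log(nL)+L)=O(\log\frac n\eps)$.

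\paragraph{Storage.}
Fix a box $B$ and a group, with height $H$. The points of $B^+$ at which $0$ is tight contribute $O(\eps^{-(d-1)/2})$ to $V_{\eps H}(B^+)$. At any other point $x$, let $Q$ be the smallest cube whose shell meets $J(x)$. By Lemma~\ref{l:tight}(i), $s(Q)<s(B)/\eps$, so there are $O(L)$ possibilities for $Q$. We distinguish two cases.

\smallskip\noindent\emph{Case 1: $J(x)$ meets another shell.}
Let $\GG$ consist of the sites of the group that lie outside $N(Q)$ and have $f_i\le2\Fm$ somewhere in $B^+$. Then $(\Pi_Q,H,\GG)$ is a frame for these points. One site of $J(x)$ has a gradient of norm $\approx H/s(Q)$, and another has a gradient of norm $O(2^{-m_0}H/s(Q))$. For large $m_0$, one of the two has $|\xi_i|\gtrsim H/s(Q)$. By Lemma~\ref{l:count}(c), this case contributes $O(L^2\eps^{-(d-1)/2})$ over all $Q$.

\smallskip\noindent\emph{Case 2: $J(x)$ lies in $S_Q$.}
By Lemma~\ref{l:tight}(ii), $J(x)$ does not lie in $C_Q$, so it lies in $R_Q$. Then $x$ has the same owner with respect to $R_Q$. Its cell $\bigcap_{i\in J(x)}E_i$ contains the cell of $x$ formed from the sites $R_Q$ and the cube $Q$ at the same level. The height $H_Q$ of that instance satisfies $H_Q\approx\Fm(x)\approx H$. By Lemma~\ref{l:stable}, replacing $H$ with $H_Q$ costs only a constant factor. Moreover, any point lies in $B^+$ for only $O(L)$ boxes $B\subseteq Q$ with $s(B)>\eps s(Q)$. So, over all boxes, the contribution of $Q$ is $O(L)$ times the bound of Lemma~\ref{l:single} with $k=k_Q$.

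\smallskip
For round bodies, summing over the $O(nL)$ boxes and using Lemma~\ref{l:shells} gives a total of
\[
 O\Big(nL^3+L^4\sum_Q\min(k_Q,\eps^{-1/2})\Big)\,\eps^{-(d-1)/2}=O\big(nL^6\eps^{-(d-1)/2}\big).
\]
Without roundness, the same sum is $O(nL^{9/2}\eps^{-d/2+1/4})$.

This accounts for the level $\eps H$. At a level $\alpha H$ with $\eps\le\alpha\le1$, the same argument applies to the same boxes and cores, since the hypotheses of Lemma~\ref{l:tight} only become weaker. It gives the same bounds with $\alpha$ in place of $\eps$ outside the logarithms. The sum in Lemma~\ref{l:search} is therefore geometric, and Theorem~\ref{t:scaling} follows.

\section{Answering ANN Queries for Bregman Divergences}\label{s:bregman}

The function $D(\cdot,p)-F$ is affine for every $p$. So we begin by counting cells for affine functions.

\subsection{Envelopes of Few Hyperplanes}

\begin{lemma}\label{l:affine}
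Let $\Omega$ be a unit cube, let $r=1$, and let $f_1,\dots,f_k$ be affine with gradients of norm $O(1)$. For $0<h\le1$, we have $V_h(\Omega^+)\lesssim k\,h^{-e(d)}$.
\end{lemma}

\begin{proof}
Assume that $\Fm$ vanishes at the center of $\Omega$. Functions exceeding a large constant there are never tight and are never owners, so we discard them. Then $\Omega^+$ has a frame with $H=1$.

Let $\Omega'$ be the cube of side $5$ concentric with $\Omega$. For a large constant $C$, define
\[
 P=\{(x,y):x\in\Omega',\ -C\le y\le\Fm(x)\},\qquad
 Z=\{(x,y):x\in\Omega^+,\ h/2\le\Fm(x)-y\le h\}.
\]
The polytope $P\subset\RE^{d+1}$ has $O(k)$ facets, and its inradius and diameter are $\approx1$. The points of $Z$ have depth $\approx h$ in $P$. For $Z'\subseteq Z$, let
\[
 W(Z')=\frac1h\int_{Z'}\frac{dx\,dy}{\vol E(x,h)},
\]
so that $V_h(\Omega^+)=2W(Z)$. We have two bounds on $W$. First, by the Cauchy--Schwarz inequality and Lemma~\ref{l:count}(a),
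\begin{equation}\label{e:W1}
 W(Z')\lesssim h^{-d/2}\,(\vol Z'/h)^{1/2}.
\end{equation}
Second, let $z=(x,y)\in Z$ and $(v,\lambda)\in M_P(z)$. Then $|v|\lesssim1$ and $|\ang{\nabla f_i,v}-\lambda|\le g_i$ for all $i$, so $|\ang{\xi_i,v}|\le2g_i$. Thus $M_P(z)$ projects into $O(1)E(x,h)$, and its vertical chords have length at most $2h$. It follows that
\begin{equation}\label{e:W2}
 W(Z')\lesssim\int_{Z'}\frac{dz}{\vol M_P(z)}.
\end{equation}

Now follow $z$ down a flag of faces. Let $P_0=P$ and $z_0=z$. For $i\ge0$, let $t_i$ be the depth of $z_i$ in $P_i$. The ray from the centroid of $P_i$ through $z_i$ exits at a point $z_{i+1}$ of a facet $P_{i+1}$ of $P_i$. Since $m\le d$, this defines $t_0,\dots,t_m$ for almost every $z$. Partition $Z$ into classes $Z_\beta$ according to the dyadic numbers $\beta_i\le1$ with $t_i\in(\beta_i/2,\beta_i]$. There are $O(1)$ choices for $\beta_0\approx h$.

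Suppose that $z_i$ is uniformly distributed in $P_i$. Given the facet $P_{i+1}$, the point $z_{i+1}$ is uniform in it and independent of $t_i$, and $t_i$ has density at most $d+1$. Hence $\vol Z_\beta\lesssim h\beta_1\cdots\beta_m$, and \eqref{e:W1} gives
\begin{equation}\label{e:flag0}
 W(Z_\beta)\lesssim h^{-d/2}(\beta_1\cdots\beta_m)^{1/2}.
\end{equation}

We claim that also
\begin{equation}\label{e:flagi}
 W(Z_\beta)\lesssim k^i\,\beta_i^{-(d-i)/2}\qquad\text{for }1\le i\le m.
\end{equation}
Consider a step $l<i$ with $\beta_l\le1/2$. Let $c$ be the centroid of $P_l$, and let $a$ be its distance from the affine hull of $P_{l+1}$. The body $M_{P_l}(z_l)$ contains both $(1-t_l)M_{P_{l+1}}(z_{l+1})$ and $\pm t_l(z_{l+1}-c)$. So its volume is at least a constant times $a\,t_l\vol M_{P_{l+1}}(z_{l+1})$. The volume element satisfies $dz_l\le a\,dt_l\,dz_{l+1}$, and $dt_l/t_l$ integrates to $O(1)$ over the class. Up to a constant, the integral of $1/\vol M$ in $P_l$ is therefore at most the sum of the corresponding integrals in its $O(k)$ facets.

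Starting from \eqref{e:W2}, repeat this until we reach $P_i$, or some earlier $P_l$ with $\beta_l=1$. In the first case, apply Lemma~\ref{l:macbeath} in dimension $d+1-i$. In the second, that lemma bounds the integral in $P_l$ by $O(1)$. This proves \eqref{e:flagi}.

Take the geometric mean of \eqref{e:flag0}, with weight $d/(d+m)$, and the $m$ bounds \eqref{e:flagi}, each with weight $1/(d+m)$. This gives
\[
 W(Z_\beta)\lesssim k^{\frac{m(m+1)}{2(d+m)}}\;h^{-e(d)}\prod_{i=1}^m\beta_i^{\frac i{2(d+m)}}.
\]
The exponent of $k$ is at most $1$, because $m(m-1)\le2d$. The exponent of each $\beta_i$ is positive, so the sum over the classes converges.
\end{proof}

\subsection{ANN Data Structure for Bregman Divergences}

We need the following consequences of admissibility. Part (ii) is a differential form of the inner-cluster lemma of~\cite{AAFM}.

\begin{lemma}\label{l:bregman}
Let $D$ be $\tau$-admissible, and let $q,p,p'\in\XX$ with $q\ne p$.
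\begin{enumerate}
\item[(i)] $|\nabla_q\log D(q,p)|\le\tau/|q-p|$.
\item[(ii)] $|\nabla_p\log D(q,p)|\le\tau^3/|q-p|$.
\item[(iii)] There is a constant $K$ such that $|q-p|\ge K|q-p'|$ implies $D(q,p)>D(q,p')$.
\end{enumerate}
\end{lemma}

We use the boxes of Section~\ref{s:boxes}. By Lemma~\ref{l:inner} and part (ii), all the sites of the inner cluster have the same divergence up to a factor of $1+O(\eps)$. So we store any one of them.

For the outer sites, order $S$ by farthest-point traversal~\cite{Gon85}. That is, repeatedly choose the site $p$ whose distance $r_p$ to the sites already chosen is largest, with $r_p=\infty$ for the first. For any $\lambda>0$, the sites with $r_p\ge\lambda$ are at least $\lambda$ apart, and every site is within $\lambda$ of one of them.

Let $B$ be a box of side $s$ that meets $\XX$. Since $\widehat B\in\QQ$, some site lies within $O(s)$ of $B$. By (iii), only sites within $O(s)$ of $B$ can be nearest to a query in $B$. Replace each such outer site by a site $p$ with $r_p\ge\eps s$ within distance $\eps s$ of it, and call the resulting set $R_B$. By (ii), this costs a factor of $1+O(\eps)$. Each $R_B$ has $O(1)$ sites with $r_p\ge s$. A given site satisfies $\eps s\le r_p<s$ for $O(L)$ values of $s$, and it is near $O(1)$ boxes of each size. Therefore
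\[
 \sum_B|R_B|\lesssim nL .
\]

Suppose that $R_B$ is nonempty. Fix $q_0\in B\cap\XX$, and let $H=\min_{p\in R_B}D(q_0,p)$. The sites of $R_B$ are at distance at least $s$ from $B$. By (i), each $D(\cdot,p)$ varies by at most a constant factor on the convex set $B\cap\XX$. So we may discard the sites for which $D(q_0,p)$ exceeds a large constant times $H$, and an additive error of $\eps H$ is a relative error of $O(\eps)$.

The remaining sites satisfy $|\nabla_qD(q_0,p)|\lesssim H/s$. Subtract one of the functions $D(\cdot,p)$ from all of them. The results are affine functions, defined on all of $\RE^d$, with gradients of norm $O(H/s)$. Apply Lemma~\ref{l:search} with $\Omega=B$ and $r=s$. After scaling, Lemma~\ref{l:affine} bounds the storage by $O(|R_B|\,\eps^{-e(d)})$.

A query takes time $O(\log(nL)+L)$ and reports the better of two candidates. Summing the storage over the boxes proves Theorem~\ref{t:bregman}.

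\section{A Lower Bound for Scaling Distances}\label{s:lower}

We now prove Theorem~\ref{t:lower}. We combine the bump construction familiar from entropy bounds for convex bodies~\cite{Bro76} with a standard encoding argument.

Let $\delta=\sqrt{C\eps}$ for a large constant $C$. Choose $M\approx\delta^{-(d-1)}$ unit vectors $u_1,\dots,u_M$ at least $3\delta$ apart. Let $\psi:\RE^d\to[0,1]$ be smooth, equal to $1$ on $\frac12\BB$, and equal to $0$ outside $\BB$. For $A\subseteq\{1,\dots,M\}$, define
\[
 N_A(y)=|y|\bigg(1-4\eps\sum_{a\in A}\psi\Big(\frac{y/|y|-u_a}{\delta}\Big)\bigg).
\]
The bumps have disjoint supports, and on the unit sphere they change the first two derivatives of $|y|$ by $O(1/C)$. So for $|y|=1$, the Hessian of $N_A$ annihilates $y$ and has its other eigenvalues in $[1/2,2]$. Thus $\{N_A\le1\}$ is a fat convex body with principal curvatures $\approx1$. By Blaschke's rolling theorem, it is smooth and round.

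Let $k=2(t+1)$. Choose $\lfloor n/k\rfloor$ centers at least $10$ apart, and place $k$ sites within $\eps/100$ of each. Any leftover sites are placed far away with the Euclidean distance. For each center $c$ and each index $a$, choose one of the $k$ sites at $c$, and put $a$ in its set $A$. The distance function of a site $p$ with set $A$ is $N_A(x-p)$. An instance is thus a word of $T=\lfloor n/k\rfloor M$ letters from an alphabet of size $k$.

At the query point $c+u_a$, the chosen site has distance at most $(1+\eps/100)(1-4\eps)$, and every other site has distance at least $1-\eps/100$. So the answer reveals the corresponding letter. An evaluation $f_i(x)$ depends on at most one letter, whose position is determined by $i$ and $x$. It depends only on whether that letter names site $i$. If it does, call the evaluation a \emph{hit}.

Fix the stored bits. We guess a word in rounds. In each round, take the first undetermined letter and simulate its query. First guess, uniformly among $t+1$ possibilities, which evaluation is the first hit on this letter, or that there is none. Whenever an evaluation depends on another undetermined letter, guess that letter uniformly. Correct guesses determine all the evaluations. They also determine the queried letter, from either the hit or the output.

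A round that determines $l\le t+1$ letters is correct with probability $1/((t+1)k^{l-1})=2k^{-l}$. There are at least $T/(t+1)$ rounds. So each word that gives rise to these stored bits is produced with probability at least $2^{T/(t+1)}k^{-T}$. At most a fraction $2^{-T/(t+1)}$ of all words can therefore share the same stored bits. The number of bits is thus $\Omega(T/(t+1))=\Omega(n/((t+1)^2\eps^{(d-1)/2}))$, as required.

\section{Deferred Technical Details}\label{s:deferred}

\subsection{On Scaling Functions}

\begin{proof}[Proof of Lemma~\ref{l:deriv}]
Fatness gives $f_i(x)\approx w_i|x-p_i|$. By sublinearity, $f_i$ is $O(w_i)$-Lipschitz. The identity is Euler's relation for homogeneous functions. It implies that $|\nabla f_i|\gtrsim w_i$, and that the angle between $\nabla f_i(x)$ and $x-p_i$ is bounded away from $\pi/2$.

Write $v=z+\lambda(x-p_i)$ with $z\perp\nabla f_i(x)$. By the angle bound, $|z|\approx|v^\perp|$. The Hessian annihilates $x-p_i$. So $\nabla^2f_i[v,v]=\nabla^2f_i[z,z]$, which equals $|\nabla f_i|\,|z|^2$ times the normal curvature, in direction $z$, of the level set through $x$. This level set is a homothet of $\partial K_i$ of diameter $\approx|x-p_i|$. Its normal curvatures are $O(1/|x-p_i|)$ by smoothness. If $K_i$ is round, they are also $\Omega(1/|x-p_i|)$.
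\end{proof}

\subsection{On Cells}

\begin{proof}[Proof of Lemma~\ref{l:stable}]
Halving $h$ reduces each gap by a factor of at most two, and $\Delta_i(v/2)\le\Delta_i(v)/2$. This proves the first claim.

For the second, let $E=E(x,h)$, and define $\phi_i(x+v)=g_i+\Delta_i(v)$. The functions $\phi_i$ are obtained from the $f_i$ by subtracting a common affine function. For $v\in E$ and $0\le\lambda\le1$, convexity gives $-\lambda g_i\le-\Delta_i(-\lambda v)\le\Delta_i(\lambda v)\le\lambda g_i$. So
\[
 |\phi_i-g_i|\le\lambda g_i\qquad\text{on }x+\lambda E.
\]
In particular, $3h/4\le\min_i\phi_i(y)\le\phi_j(y)\le5h/4$, which proves the bound on $f_j(y)$.

Use primes for quantities at $y$. Then $g_i'\ge3g_i/4-5h/4+h\ge g_i/2$, and hence the owner $j'$ of $y$ has $g_{j'}\le2h$. For $v\in E$, the points $y\pm v/2$ lie in $x+\frac34E$, so $\phi_i(y\pm v/2)-\phi_i(y)\le g_i$. Taking $i=j'$ and using convexity, $|\ang{\nabla\phi_{j'}(y),v/2}|\le2h$. Therefore $\Delta_i'(\pm v/2)\le g_i+2h\le6g_i'$, and so $v/12\in E(y,h)$.
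\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:laplace}]
Choose a constant $\Lambda$ such that each $\psi_i(x)=\Lambda|x|^2-f_i(x)$ is convex on $\BB$. Let $\psi=\max_i\psi_i$ and $\psi^*(y)=\max_{x\in\BB}(\ang{x,y}-\psi(x))$. Let $Y$ be a ball of constant radius about the origin that contains all the gradients of the $\psi_i$ on $\BB$. Define
\[
 \Phi_\eta(x)=\eta\ln\int_Y\exp\Big(\frac{\ang{x,y}-\psi^*(y)}{\eta}\Big)\,dy .
\]
Fix $x\in\BB$, and let $R(y)=\psi(x)+\psi^*(y)-\ang{x,y}$. This function is convex and nonnegative. Let $\mu$ be the probability measure on $Y$ with density proportional to $e^{-R/\eta}$. Differentiating under the integral, $\nabla\Phi_\eta(x)$ is the mean of $\mu$, which lies in $Y$. Likewise, $\nabla^2\Phi_\eta(x)$ is the covariance matrix of $\mu$ divided by $\eta$.

Let $y_i=\nabla\psi_i(x)$, so that $y_j-y_i=\xi_i$. Since $\psi\ge\psi_i$ and $\psi_i$ is convex, $\psi^*(y_i)\le\ang{x,y_i}-\psi_i(x)$. Hence $R(y_i)\le f_i(x)-\Fm(x)$, and in particular $R(y_j)=0$. So the convex body $K=\{y\in Y:R(y)\le\eta\}$ contains both $y_j$ and
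\[
 y_j-\frac{\eta}{f_i(x)-\Fm(x)+\eta}\,\xi_i .
\]
For $l\ge1$, the set $\{y\in Y:R(y)\le l\eta\}$ lies in $y_j+l(K-y_j)$. Therefore
\[
 \int_Ye^{-R/\eta}\,dy\le\sum_{l\ge1}e^{1-l}\,l^d\vol K\lesssim\vol K,
\]
and so $\mu$ dominates a constant multiple of the uniform distribution on $K$.

Let $\omega$ be the length of the range of $\ang{y,v}$ over $K$. Under the uniform distribution, $\ang{y,v}$ has density at most $d/\omega$, because $K$ contains the cones joining any slice to the two extreme points. Thus its variance is $\gtrsim\omega^2$, and the same is true under $\mu$. The two points found above give $\omega\ge\eta|\ang{\xi_i,v}|/(f_i(x)-\Fm(x)+\eta)$, which completes the proof.
\end{proof}

\subsection{On Bregman Divergences}

\begin{proof}[Proof of Lemma~\ref{l:bregman}]
Part (i) restates the first admissibility condition. For (ii), observe that
\[
 D(p,q)\le D(p,q)+D(q,p)=\ang{\nabla_qD(q,p),q-p}\le\tau D(q,p).
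\]
Since $\nabla_pD(q,p)=-\nabla^2F(p)(q-p)$, the second condition, with $p$ and $q$ exchanged, gives
\[
 |\nabla_pD(q,p)|\le\frac{\tau^2D(p,q)}{|q-p|}\le\frac{\tau^3D(q,p)}{|q-p|}.
\]
For (iii), let $K\ge2$. By Taylor's theorem, for some $y$ on the segment $qp'$,
\[
 D(q,p')\le\tfrac12\|\nabla^2F(y)\|\,|q-p'|^2\le\frac{\tau^2D(y,p)\,|q-p'|^2}{2|y-p|^2}.
\]
Every point of this segment is at distance at least $|q-p|/2$ from $p$, so $D(y,p)\lesssim D(q,p)$ by (i). Thus $D(q,p')\lesssim D(q,p)/K^2$, and the claim follows for large $K$.
\end{proof}

\end{document}
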